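\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Conv}{\operatorname{Conv}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}{Observation}
\newtheorem{defini}{Definition}

\begin{document}

\title{An Edge in Superpolylogarithmically Many Empty Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ points in the plane, no three on a line. Three of them span an empty triangle if no further point lies inside it. B\'ar\'any conjectured that the largest number of empty triangles with a common edge tends to infinity with $n$. We prove that this number grows faster than every power of $\log n$: there is always an edge in at least $\exp((\log n)^{1/4-o(1)})$ empty triangles. The same bound holds for empty simplices with a common facet in every fixed dimension. The proof shows that a set without such an edge has approximate additive structure, and then uses Freiman's theorem to locate a part of the set in which an edge of large degree is forced.
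\end{abstract}

\section{Introduction}

Throughout, $S$ is a planar point set in general position\footnote{In $\R^d$ this means that no $d+1$ of the points lie on a hyperplane.} and $n=|S|$. A triangle with vertices in $S$ is \emph{empty} if it contains no other point of $S$. The \emph{degree} of an edge $pq$, with $p,q\in S$, is the number of empty triangles that have $pq$ as a side. We write $\deg(S)$ for the largest degree of an edge.

Katchalski and Meir~\cite{KM} showed that the minimum number of empty triangles is $\Theta(n^2)$, so the average degree can be bounded. B\'ar\'any conjectured that $\deg(S)$ nevertheless tends to infinity with $n$. The conjecture appeared in a paper of Erd\H{o}s~\cite{Erdos} in 1992 and was restated in~\cite{BK,BMP}. B\'ar\'any and K\'arolyi~\cite{BK} proved that $\deg(S)\ge10$ for large $n$, which to our knowledge is the best published lower bound. A construction of B\'ar\'any and Valtr~\cite{BV} has $\deg(S)=(4+o(1))\sqrt n$; see~\cite{BMR}.

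More is known for random sets. For uniform samples from a convex body, B\'ar\'any, Marckert and Reitzner~\cite{BMR} showed that $\deg(S)$ has expectation $\Omega(n/\log n)$, and Reitzner and Temesvari~\cite{RT} improved this to $\Theta(n)$. Motivated by the conjecture, Fabila-Monroy, Hidalgo-Toscano, Perz and Vogtenhuber~\cite{FHPV} asked whether empty triangles must also accumulate over some point of the plane. They found that they need not: squared Horton sets have $\Theta(n^2)$ empty triangles, and only $O(n)$ of these share an interior point.

We show that empty triangles do accumulate on an edge, and at a superpolylogarithmic rate.

\begin{theorem}\label{thm:main}
For every $0<\gamma<1/4$ and all sufficiently large $n$, every set $S$ of $n$ points in general position in the plane satisfies
\[\deg(S)>\exp\big((\ln n)^\gamma\big).\]
\end{theorem}

\begin{corollary}\label{cor:space}
For $d\ge2$, $0<\gamma<1/4$ and all sufficiently large $n$, every set of $n$ points in general position in $\R^d$ spans more than $\exp((\ln n)^\gamma)$ empty $d$-simplices with a common facet.
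\end{corollary}

We do not determine the exact order of growth, and we do not claim that the exponent $1/4$ is best possible.

The proof has two halves. In the first, we show that a set of small degree is essentially one-dimensional in every system of coordinates, and deduce that it cannot contain two densely filled rows. In the second, we find such rows. Small degree forces many empty triangles to have their vertices in three thin horizontal layers. Since three collinear points on three parallel lines satisfy an additive relation, the layers have large additive energy, and Freiman's theorem shows that they are dense over a long range of scales.

Several ingredients have earlier sources. Looking for large degree at a closest pair goes back to~\cite{BMR}. The fact that points with empty cones lie on Lipschitz graphs is classical~\cite{Mattila}. Lemma~\ref{lem:good} is a concentration-compactness argument in the sense of Lions~\cite{Lions}, and is related to the work of Charalambides and Christ~\cite{CC} on near equality in Young's inequality. The passage from Young's inequality to Freiman's theorem in Lemma~\ref{lem:freiman} follows a route taken by Christ~\cite{Christ}.

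\paragraph{Outline.}
Section~\ref{sec:low} fixes the parameters and gives two basic properties of sets of small degree. Section~\ref{sec:rows} excludes dense rows, and Section~\ref{sec:layers} produces the three layers. In Section~\ref{sec:triples} we analyze the layers and prove Theorem~\ref{thm:main}.

\section{Low-degree sets}\label{sec:low}

Fix $\gamma$, and fix $0<\varepsilon<1$ with $\gamma(4+6\varepsilon)\le1$. Define $\lambda$ by $\ln n=\lambda^{4+6\varepsilon}$, and put
\[
\omega=\lambda^\varepsilon,\quad D=e^\lambda,\quad R=\lceil\exp(\lambda^2\omega)\rceil,\quad \delta=1/R,\quad T=\exp(\lambda^2\omega^3).
\]
Then $D\ge\exp((\ln n)^\gamma)$. All asymptotic notation refers to $n\to\infty$, and $n$ is always assumed to be large. Note that $\ln n\le D$ and $\exp(O(\lambda^4\omega^5))=n^{o(1)}$. The \emph{height} of a point is its $y$-coordinate.

\begin{defini}
A set $P$ of at most $n$ points in general position, with distinct heights, is a \textbf{low-degree set} if $\deg(P)\le D$.
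\end{defini}

The intersection of a low-degree set with a convex region is a low-degree set. So is its image under a projective map that preserves horizontal lines and is finite on its convex hull.

Let $A\subset P$ and $z\in P\setminus\Conv(A)$. The \emph{blockers} of $z$ are the points of $P\setminus(A\cup\{z\})$ in $\Conv(A\cup\{z\})$. Pairs of $A$ that are consecutive in the radial order around $z$ form interior-disjoint triangles with $z$, which gives the following.

\begin{obs}\label{obs:fan}
If $z$ has at most $k$ blockers, then at least $|A|-1-k$ radially consecutive pairs of $A$ form an empty triangle with $z$.
\end{obs}

Given $f\colon A\to\R$, we call $z$ a \emph{viewer} of $(A,f)$ if it has at most $|A|/2$ blockers, and one of the two radial orders around $z$ lists $p$ before $q$ whenever $f(q)\ge f(p)+1$.

\begin{lemma}\label{lem:viewers}
Let $P$ be a low-degree set and let $A\subset P$ with $|A|\ge4$. If $f$ maps at most $\mu$ points of $A$ into each interval of length one, then $(A,f)$ has at most $12D\mu$ viewers.
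\end{lemma}

\begin{proof}
Sort $A$ by $f$. The rank of a point in this order differs by at most $\mu$ from its rank around a viewer. Hence at most $(2\mu+1)|A|\le3\mu|A|$ pairs are consecutive around some viewer. Each of these pairs is in at most $D$ empty triangles. By Observation~\ref{obs:fan}, each viewer forms at least $|A|/4$ empty triangles with them.
\end{proof}

Partition the plane by a grid of squares of side $\delta$. A square is \emph{crowded} if it contains at least two points of $P$.

\begin{lemma}\label{lem:crowded}
For a low-degree set $P$, at most $D^{25}R$ crowded squares meet $[-1,2]^2$.
\end{lemma}

\begin{proof}
We first show that within distance $O(D\delta)$ of each crowded square there is a point of $P$ that is the apex of an open cone of angle $D^{-11}$ disjoint from $P$.

Start with two points $a,b$ in the square. As long as the disk of radius $3D|ab|$ about $b$ contains two points at distance less than $0.9|ab|$, replace $a,b$ by these two. The process ends, and $b$ moves by $O(D\delta)$ in total. Apply a similarity so that the final pair is $a=(-1,0)$, $b=(0,0)$.

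For $z=(x,y)$ with $y>0$, let $I(z)=[x/y,(x+1)/y]$. If $c$ lies in the triangle $abz$, then $I(z)\subset I(c)$. So for every point of $P$ above the $x$-axis, the value $x/y$ lies in one of the at most $D$ intervals $I(c)$ for which $abc$ is empty.

Consider those $c=(x,y)$ for which $I(c)$ meets $[D^2,\infty)$. If $x\le D$, then $x>-1$ and $y\le2/D$. By the choice of $a,b$, the $x$-coordinates of these points are at least $0.8$ and differ pairwise by at least $0.8$. In the measure $dt/t$, the interval $I(c)$ has size at most $1/x$. Including the points with $x>D$, the total size is at most
\[1.25(1+\ln D)+1\le2\ln D.\]
The interval $[D^2,D^5]$ has size $3\ln D$. It therefore contains an uncovered interval of size at least $\ln D/(D+1)$, and hence of length at least one. This gives the cone.

If there are $N$ crowded squares meeting $[-1,2]^2$, we obtain $\Omega(N/D^2)$ apexes in $[-2,3]^2$ at mutual distance at least $\delta$. Each of their cones contains a translate, with the same apex, of one of $O(D^{11})$ fixed cones of angle $D^{-11}/3$. If two apexes use the same fixed cone, then their projections along its axis differ by $\Omega(\delta D^{-11})$. Thus $N=O(D^{24}R)$.
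\end{proof}

\section{Dense rows}\label{sec:rows}

\begin{defini}
A set $P$ has \textbf{dense rows} with exponent $K$ if there are sets $X,Y\subset\{0,\dots,R\}$, each of size at least $R/D^K$, such that each of the boxes
\[
\{|x-i\delta|\le2\delta,\ |y|\le\delta\}\ \ (i\in X),\qquad
\{|x-j\delta|\le2\delta,\ |y-1|\le\delta\}\ \ (j\in Y)
\]
contains at least $\sqrt n$ points of $P$.
\end{defini}

\begin{lemma}\label{lem:rows}
For fixed $K$ and large $n$, no low-degree set has dense rows with exponent $K$.
\end{lemma}

\begin{proof}
Suppose that $P$ has such rows. We show that many thin tubes joining the rows have a long, almost empty stretch between two well populated places. Then we count the empty triangles across these stretches.

Put $L=D^{2K+33}$ and $k^*=\lceil\log_2D^{2K+26}\rceil=O(\lambda)$. In this proof, a \emph{line} is one of the lines $x=\ell(y)=(1-y)i\delta+yj\delta$ with $(i,j)\in X\times Y$. For $0\le k\le k^*$ let
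\[
\Sigma_k(\ell)=\{|x-\ell(y)|\le(k+3)\delta\},\qquad M_k=\sqrt n\,(\delta/100)^k=n^{1/2-o(1)}.
\]
A height $s\in[0,1]$ is \emph{$k$-heavy} for $\ell$ if $\Sigma_k(\ell)$ contains at least $M_k$ points with $|y-s|\le\delta$. In that case two of these points lie in the same grid square. The heights $0$ and $1$ are $0$-heavy, and a $k$-heavy height is also $(k+1)$-heavy.

Let $k<k^*$, and let $s<t$ be $k$-heavy with $t-s\ge L\delta$. Let $h$ be the largest of $\delta,2\delta,4\delta,\dots$ with $h\le(t-s)/L$. We call $(k,s,t)$ a \emph{gap} of $\ell$ if $\Sigma_{k+1}(\ell)$ contains at most $M_k/10$ points with heights in $[s+h,t-h]$. Otherwise this interval contains a $(k+1)$-heavy height.

If $\ell$ has no gap, repeated subdivision gives $2^{k^*}+1$ heights that are $k^*$-heavy and at least $(2L)^{-k^*}$ apart. The subdivision can be carried out because
\[(2L)^{-k^*}=\exp(-O(\lambda^2))\ge L\delta.\]
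Then $\Sigma_{k^*}(\ell)$ meets more than $D^{2K+26}$ of the crowded squares counted in Lemma~\ref{lem:crowded}. Each square meets this tube for $O(\lambda R)$ lines, so only $O(\lambda R^2/D^{2K+1})$ lines have no gap. Hence at least $R^2/(2D^{2K})$ lines have a gap, and we fix one gap for each.

Consider such a line, and let $E=\lceil3D\rceil$. For $0\le e\le E$ put
\[
\Pi_e(s)=P\cap\{|y-s|\le(1+e/E)h,\ |x-\ell(y)|\le(k+3+e/E)\delta\},
\]
and define $\Pi_e(t)$ likewise. Since $2^E>n^2$, there is an $e<E$ such that neither set more than doubles from $e$ to $e+1$. Exchanging the names of $s$ and $t$ if necessary, let $m=|\Pi_e(s)|\le|\Pi_e(t)|$. Note that $m\ge M_k$.

Take the $\lfloor m/4\rfloor$ points of $\Pi_e(t)$ whose heights are closest to $s$. Each has at most $m/4+M_k/10$ blockers with respect to $\Pi_e(s)$. By Observation~\ref{obs:fan}, the line yields at least $m^2/10$ empty triangles with two vertices in $\Pi_e(s)$ and one in $\Pi_e(t)$.

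The \emph{type} of the line consists of $k$, $e$ and $h$, the numbers $s$ and $\ell(s)$ rounded down to multiples of $\delta/(10E)$, and the slope $d\ell/dy$ rounded down to a multiple of $\delta/(10Eh)$. For two lines of the same type, the set $\Pi_e(s)$ of either one is contained in the set $\Pi_{e+1}(s)$ of the other. The point $(\ell(s),s)$ is within $O(\lambda\delta)$ of a crowded square, so the number of types with a given $h$ is at most
\[
O(\lambda E)\cdot D^{25}R\cdot O(\lambda E)^2\cdot O(EhR)\le D^{30}hR^2.
\]
There are fewer than $D/2$ values of $h$. Thus some type is shared by at least $1/(D^{2K+31}h)$ lines.

Let $m_0$ be the value of $m$ for one of these lines. Each of them yields at least $m_0^2/40$ triangles. All these triangles have a side spanned by one set of at most $2m_0$ points, so at most $2m_0^2D$ of them are distinct. A triangle has two vertices whose heights differ by at least $Lh/2$, and both are within $O(\lambda\delta)$ of the line. This leaves $O(\lambda/(Lh))$ choices for $j-i$, and then $O(\lambda)$ choices for $i$. Therefore
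\[
\frac{m_0^2}{40D^{2K+31}h}\le 2m_0^2D\cdot O\Big(\frac{\lambda^2}{Lh}\Big).
\]
It follows that $L=O(\lambda^2D^{2K+32})$, a contradiction.
\end{proof}

\section{Thin layers}\label{sec:layers}

The heights of an arbitrary point set can be spread over as many scales as there are points. We show that this does not happen in a low-degree set. A \emph{level} is a strip $\{2^i\le y<2^{i+1}\}$ with $i\in\mathbb Z$.

\begin{lemma}\label{lem:levels}
If $P$ is a low-degree set in the half-plane $y>0$, then at least $0.99|P|$ of its points lie in a union of at most $T$ levels.
\end{lemma}

\begin{proof}
Suppose not. We construct a pair $(A,f)$ with more viewers than Lemma~\ref{lem:viewers} allows. We say that an interval \emph{carries} the points whose $x$-coordinates lie in it.

\emph{Step 1. Passing to light levels.}
Let $N=|P|$, $\varphi=1/(\lambda\omega^2)$ and $\mu_j=N/D^{7j}$. For some integer $0\le j\le10^4/\varphi$, the levels whose numbers of points lie in $(\mu_{j+1},\mu_j]$ together contain at most $\varphi N/10^4$ points. Call these points \emph{exceptional}. Put $\mu=\mu_{j+1}$, and call the points in levels with at most $\mu$ points \emph{light}.

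At most $D^{7j}\le T$ levels have more than $\mu_j$ points. They cut the remaining points, of which there are at least $N/100$, into at most $2D^{7j}$ horizontal strips. The strips with fewer than $\mu_j/1000$ points contain at most $N/500$ points in total. Those in which more than a $\varphi$-fraction is exceptional contain at most $N/10^4$. Restrict $P$ to a strip of neither kind. Then $\mu\ge1$, $|P|\ge D^7\mu/1000$, at most $\varphi|P|$ points are exceptional, and all others are light. Moreover,
\begin{equation}\label{eq:light}
\text{each range of heights }[t,2t]\text{ contains at most }2\mu\text{ light points.}
\end{equation}
Property~\eqref{eq:light} is preserved by scaling and by $(x,y)\mapsto(x/y,1/y)$.

\emph{Step 2. Choosing a block.}
Put $m=\lceil D^5\mu\rceil$ and $\nu=\lceil\lambda\omega\rceil$. Cut the middle third of $P$, in order of height, into blocks of $m$ points. By averaging, some group of $6\nu+1$ consecutive blocks contains only $O(\varphi\nu m)\le m/10^4$ exceptional points. Let $P_0$ be the block of this group with the least ratio $\rho$ of largest to smallest height. On one side of $P_0$ there are at least $3\nu$ blocks of the group.

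By the two maps above, we may assume that this is the upper side and that the heights of $P_0$ range from $1$ to $\rho$. By~\eqref{eq:light}, $\rho\ge D$. All points with heights in $[1,\rho^{3\nu}]$ belong to the group. So there are at most $7\nu m$ of them, and more than $20\nu m$ points lie above them.

\emph{Step 3. Choosing a direction.}
Among the strips $|x-\theta y-\xi|\le w$ that contain at least $m/2$ points of $P_0$, take one with least $w$. After an affine change of $x$, it is $|x|\le1$. Call the points of $P_0$ in it the \emph{core}.

Let $A$ consist of the lowest $20\nu m$ points above height $\rho^{3\nu}$, and put $\kappa=\rho^{-2\nu}$. For $(x,y)\in A$ and $(x',y')$ in the core,
\[
\Big|\frac{x-x'}{y-y'}-\frac xy\Big|\le2\rho^{1-3\nu}\Big(1+\Big|\frac xy\Big|\Big).
\]
Hence every core point is a viewer of $(A,f)$ for $f=\kappa^{-1}\operatorname{arsinh}(x/y)$. By Lemma~\ref{lem:viewers}, there is a $\theta_0$ such that at least $m/(24D)$ points of $A$ satisfy $|x/y-\theta_0|\le2\kappa(1+|\theta_0|)$. Call them the \emph{far points}.

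Suppose that a strip $|x-\theta_0y-\xi|\le w$ contains $0.9m$ points of $P_0$. Then $w\ge1$. By~\eqref{eq:light}, the strip contains two core points whose heights differ by at least one. This gives $|\theta_0|\le2w+2$, and so $1+|\theta_0|\le5w$. Now replace $x$ by $(x-\theta_0y)/(\rho(1+|\theta_0|))$. In the new coordinates the core lies in $|x|\le1$, the far points lie in $|x|\le\kappa y$, and
\begin{equation}\label{eq:wide}
\text{no interval of length }\rho^{-2}\text{ carries }0.9m\text{ points of }P_0.
\end{equation}

\emph{Step 4. Each band is either narrow or spread out.}
For $1\le k<\nu$, let $P_k$ be the set of points with heights in $(\rho^k,\rho^{k+1}]$. We call $P_0,\dots,P_{\nu-1}$ the \emph{bands}. Put $\mu'=D^2\mu$. For an interval $I$, let $I^+$ be the concentric interval that is $\rho^3$ times as long. Counting only points of $P_k$, call $I$ \emph{bad} for $P_k$ if it carries $a\ge\mu'$ light points, $I^+$ carries at most $1.1a$ light points, and at least $\mu'$ points are not carried by $I^+$.

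If $I$ is bad, then $I^+$ carries at least $0.3a$ exceptional points of $P_k$. Indeed, let $A$ be the set of the $a$ light points and let $f=y/\rho^k$. Take the $\lfloor24D\mu\rfloor+1\le a/10$ points of $P_k$ that are horizontally nearest to $I^+$ on one side of it. Projecting $A$ from such a point onto the vertical line through the center of $I$ changes each height by at most $\rho^{k+1}/(\rho^3-1)<\rho^k/2$. With fewer than $0.3a$ exceptional points, all these points would be viewers of $(A,f)$. This contradicts~\eqref{eq:light} and Lemma~\ref{lem:viewers}.

In each band, mark as \emph{discarded} the exceptional points and the points carried by $I^+$ for some bad $I$. The other points of the bands are \emph{retained}. A finite family of intervals has a subfamily with the same union that covers no point more than twice. Since $1.1a\le4\cdot0.3a$, at most $9m/10^4$ points are discarded.

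No interval centered at the $x$-coordinate of a retained point is bad for its band. Also, a number between $\mu'$ and $7\nu m$ can be multiplied by $1.1$ only $O(\lambda)$ times without leaving this range. By iterating $I\mapsto I^+$ we obtain a number $\Lambda$ with $\rho^3\le\Lambda\le\rho^{O(\lambda)}$ and the following property.
\begin{quote}
$(\ast)$ If an interval of length $s$ carries at least $\mu'$ retained points of $P_k$, then some interval of length $\Lambda s$ carries all but at most $\mu'$ points of $P_k$.
\end{quote}

\emph{Step 5. Too many viewers.}
Put $w=\Lambda^{-3}$. Call a band \emph{narrow} if the hypothesis of $(\ast)$ holds for it with $s=w$. For each narrow band, take the interval of length $\Lambda^{-2}$ given by $(\ast)$, and remove its open $w$-neighborhood from $[-1,1]$. By $(\ast)$ and~\eqref{eq:wide}, each removed interval carries fewer than $\mu'$ retained points of $P_0$.

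At most $\nu+1$ intervals remain. They carry at least $0.49m$ retained points of $P_0$, and their $(w/2)$-neighborhoods are disjoint. By averaging, one of them, $J$, carries $a_0\ge m/(3\nu)$ retained points of $P_0$, while its $(w/2)$-neighborhood carries at most $a_0/20$ discarded points. Inside this neighborhood, each interval of length $w$ carries at most $\nu\mu'$ retained points.

The convex region
\[\Gamma=\{y\ge1,\ \operatorname{dist}(x,J)\le2\kappa y\}\]
contains the far points. Up to height $\rho^\nu$ it is carried by the $(w/2)$-neighborhood of $J$. Put $H=\Lambda^4$, and for $t\ge1$ let $A_t$ be the set of retained points in $\Gamma$ of height at most $H^t$. Since $a_0\le|A_t|\le7\nu m$, there is a $t=O(\ln\nu)$ with $|A_{t+1}|\le1.1|A_t|$. Note that $H^{t+1}=\rho^{O(\lambda\ln\nu)}\le\rho^\nu$.

Let $z$ be one of the lowest $\lfloor12D\nu\mu'\rfloor+1$ points of $P\cap\Gamma$ above height $H^{t+1}$. These exist because there are at least $m/(24D)$ far points, and their number is at most $a_0/10$. So $z$ has at most $(0.1+0.05+0.1)|A_t|$ blockers with respect to $A_t$. A segment from $z$ to a point of $A_t$ has
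\[|dx/dy|\le6H^{-t-1}+4\kappa<\frac{w}{2H^t}.\]
Thus projecting $A_t$ from $z$ onto the line $y=1$ changes each $x$-coordinate by less than $w/2$. Every such $z$ is therefore a viewer of $(A_t,x/w)$, which contradicts Lemma~\ref{lem:viewers}.
\end{proof}

A \emph{fan triangle} of $S$ consists of a point $z\in S$ and two points that are consecutive in the radial order around $z$ of the points below $z$. Fan triangles are empty. There are $\binom{n-1}2$ of them, and each point is a vertex of at most $3n$.

\begin{lemma}\label{lem:layers}
Let $S$ be a low-degree set of $n$ points. There are heights $y_A<y_C<y_B$ and sets $A,C,B\subset S$ such that
\begin{enumerate}
\item the heights in $A$ are within $R^{-2}(y_C-y_A)$ of $y_A$, those in $B$ are within $R^{-2}(y_B-y_C)$ of $y_B$, and those in $C$ are within the smaller of these two distances of $y_C$; and
\item at least $n^2/T^7$ fan triangles have one vertex in each of $A$, $B$ and $C$.
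\end{enumerate}
\end{lemma}

\begin{proof}
Use horizontal lines that avoid $S$ to divide it as evenly as possible among $\lceil D^2\rceil$ strips of finite width. Only $O(n^2/D)$ empty triangles have two vertices in the same strip.

Halve each strip at its middle height. Apply Lemma~\ref{lem:levels} to each half, measuring heights from the adjacent boundary line of the strip. Intersect each of the resulting levels with its half-strip and cut it into $R^2$ horizontal layers of equal width. The width of a layer is at most $R^{-2}$ times its distance from either boundary line. There are at most $T^2$ layers, and they contain $0.99n$ points. So at least $n^2/3$ fan triangles have their vertices in layers of three different strips. Take the most frequent triple of layers.
\end{proof}

\section{Extremal triples}\label{sec:triples}

In this section we assume that a low-degree set $S$ of $n$ points exists for infinitely many $n$, and we pass to subsequences freely. Take $A,B,C$ from Lemma~\ref{lem:layers}. From now on, a \emph{triangle} is a fan triangle with one vertex in each of them. Its top vertex is in $B$. Let $t(A,B,C)$ be the number of triangles.

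Put $\eta=1/(\lambda^2\omega^2)$, so that $R^\eta\to1$. Replace $A,B,C$ by nonempty subsets that maximize
\[\frac{t(A,B,C)}{(|A||B||C|)^{2/3-\eta}}.\]
The maximum is at least $n^{3\eta}/T^7$. Each pair of points is in at most $D$ triangles, so $t(A,B,C)\le D(|A||B||C|)^{2/3}$. Hence $|A||B||C|\ge n^3(DT^7)^{-1/\eta}=n^{3-o(1)}$. It follows that each of the three sets has $n^{1-o(1)}$ points and that there are $n^{2-o(1)}$ triangles. Maximality gives the following.

\begin{obs}\label{obs:extremal}
Subsets that make up fractions $a,b,c$ of $A,B,C$ span at most a fraction $(abc)^{2/3-\eta}$ of the triangles.
\end{obs}

We now dualize. Represent the line through $(u,y_A)$ and $(u',y_B)$ by the point $(U,V)=((y_B-y_C)u,(y_C-y_A)u')$. The lines through $(x,y)$ then form the dual line
\begin{equation}\label{eq:dual}
\frac{y_B-y}{y_B-y_C}\,U+\frac{y-y_A}{y_C-y_A}\,V=(y_B-y_A)x.
\end{equation}
The dual lines of $A$, $B$ and $C$ have the respective forms
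\[U+\sigma V=\iota,\qquad \sigma U+V=\iota,\qquad U+(1+\sigma)V=\iota,\]
where $\sigma$ and $\iota$ depend on the line and $|\sigma|\le3R^{-2}$. We call $\iota$ the \emph{intercept}. Translate and scale the dual plane so that the unit disk is a smallest disk meeting at least a $0.999$-fraction of each family. This is possible because no three dual lines are concurrent.

For a triangle, its \emph{witness} is the segment of its $B$-line between the crossings with its other two lines. Its \emph{position} is the crossing of its $A$-line and its $B$-line. By the definition of fan triangles, the witnesses on one $B$-line have disjoint interiors. For a point $v$ and $s>0$, take for each family the fraction of its lines that pass within distance $s$ of $v$, and let $\pi(v,s)$ be the product of these three fractions.

\begin{defini}
A triangle with position $v$ is \textbf{$K$-regular} if $|v|\le K$, its witness has length at most $\delta/2$, and $\pi(v,\delta)\ge R^{-10}$. It is \textbf{$K$-good} if in addition
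\begin{equation}\label{eq:good}
\pi(v,Ds)>(1+1/K)\,\pi(v,s)\qquad\text{for all }s\in[\delta,1/D].
\end{equation}
\end{defini}

\begin{lemma}\label{lem:good}
There is a constant $K$ such that, along a subsequence, a fraction $\Omega(1)$ of the triangles is $K$-good.
\end{lemma}

\begin{proof}
Suppose not. Pass to a subsequence on which the distributions of the intercepts in the three families converge vaguely, to measures on $\R$ of total mass $1-\xi_A$, $1-\xi_B$ and $1-\xi_C$. By our normalization, $\xi=\max(\xi_A,\xi_B,\xi_C)\le10^{-3}$.

Let $K\le D$ tend to infinity slowly. If it does so slowly enough, then the fraction of $K$-good triangles is $o(1)$. Moreover, in each family the fraction of lines with $|\iota|>K/10$ and the fraction with $|\iota|>3K$ both tend to the corresponding $\xi_A$, $\xi_B$ or $\xi_C$. Call a line \emph{outer} if $|\iota|>K/10$. We split the triangles that are not $K$-good into three cases.

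\emph{Case 1.} The position satisfies $|v|>K$. Then the $A$-line or the $B$-line is outer. If only the $A$-line is outer, the witness crosses the circle of radius $K$. If only the $B$-line is outer, its intercept satisfies $|\iota|>0.9K$, and the witness contains in its interior the point with $U=-\iota/2$. Each of these events happens at most twice per $B$-line. So all but $O(n)$ triangles of this case have two outer lines. By Observation~\ref{obs:extremal}, their fraction is at most $3\xi^{4/3}+o(1)$.

\emph{Case 2.} We have $|v|\le K$, but the triangle is not $K$-regular. Only $O(KRn)$ such triangles have a witness longer than $\delta/2$. For the others, cover the disk of radius $K$ by $O(K^2R^2)$ cells of diameter $\delta/2$. Suppose that a cell contains a position $v$ with $\pi(v,\delta)<R^{-10}$. Every triangle with a short witness and with position in this cell has its three lines within $\delta$ of $v$. By Observation~\ref{obs:extremal}, these triangles form a fraction at most $R^{-6}$. The total fraction in this case is thus $o(1)$.

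\emph{Case 3.} The triangle is $K$-regular, and~\eqref{eq:good} fails for some $s$, which we fix. Repeatedly select a remaining triangle of this case with largest $s$, denote its position and radius by $v_i$ and $s_i$, and remove all triangles of this case with position within $Ds_i/2$ of $v_i$. The removed triangles have their lines within $Ds_i$ of $v_i$.

Let $a_i,b_i,c_i$ be the three factors of $\pi(v_i,s_i)$. Their product is at least $R^{-10}$. By Observation~\ref{obs:extremal} and the failure of~\eqref{eq:good}, the fraction of triangles in this case is at most $1+o(1)$ times
\begin{equation}\label{eq:amgm}
\sum_i(a_ib_ic_i)^{2/3}\le\frac13\sum_i(a_ib_i+b_ic_i+c_ia_i).
\end{equation}
Two lines of different families that pass within $s_i$ of $v_i$ cross in the disk of radius $10s_i$ about $v_i$, and these disks are disjoint. Such lines have $|\iota|\le3K$. Hence $\sum_ia_ib_i\le(1-\xi_A)(1-\xi_B)+o(1)$, and similarly for the other two sums.

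Adding the three cases gives $1\le1-\frac23\xi+3\xi^{4/3}$. As $\xi\le10^{-3}$, this forces $\xi=0$. So the limit measures are the laws of real random variables $\alpha,\beta,\zeta$, which we take to be independent. Furthermore, both sides of~\eqref{eq:amgm} tend to one. Near equality between the arithmetic and geometric means implies
\[\sum_i\big(|a_ib_i-b_ic_i|+|a_ib_i-c_ia_i|\big)=o(1).\]
Thus the crossing of a random pair of lines from $A\times B$, from $A\times C$ or from $B\times C$ has almost the same distribution over the disks in all three cases, and lies in their union with probability $1-o(1)$. The radii of the disks tend to zero. Therefore
\[(\alpha,\beta),\qquad(\alpha,\zeta-\alpha),\qquad(\zeta-\beta,\beta)\]
have the same law.

In particular, $\alpha+\beta$ is independent of $\alpha$. Distinct translates of a probability measure on $\R$ are distinct, so $\alpha$ is almost surely constant. The same holds for $\beta$, and then $\zeta=\alpha+\beta$. Now the disk of radius $1/2$ about $(\alpha,\beta)$ meets a fraction $1-o(1)$ of each family. This contradicts the minimality of the unit disk.
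\end{proof}

We use two results on finite sets $X$ of integers; see also~\cite{TV}. In both, the constants in the conclusion depend only on those in the hypothesis. We write $kX$ for the $k$-fold sumset.
\begin{itemize}
\item (Balog, Szemer\'edi and Gowers~\cite{BS,Gowers}.) If $x_1-x_2=x_3-x_4$ has $\Omega(|X|^3)$ solutions in $X$, then some $X'\subset X$ has $|X'|=\Omega(|X|)$ and $|X'-X'|=O(|X|)$.
\item (Freiman~\cite{Freiman}.) If $|X-X|=O(|X|)$, then $X$ is contained in a progression $\{x_0+l_1x_1+\dots+l_rx_r:0\le l_i<N_i\}$ with $r=O(1)$ and $N_1\cdots N_r=O(|X|)$. Consequently, $|kX-kX|\le k^{O(1)}|X|$ for all $k\ge2$.
\end{itemize}

The \emph{index} of a dual line is $\lfloor R\iota\rfloor$.

\begin{lemma}\label{lem:freiman}
Along a subsequence, there are sets $X,Y$ of integers of absolute value $O(R)$, each of size at least $R/D^{O(1)}$, such that every $i\in X$ is the index of at least $\sqrt n$ lines of $A$ and every $j\in Y$ is the index of at least $\sqrt n$ lines of $B$.
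\end{lemma}

\begin{proof}
Fix $K$ as in Lemma~\ref{lem:good}. If the $A$-line and the $B$-line of a $K$-good triangle have indices $i$ and $j$, then $i,j=O(R)$, and its $C$-line has index $i+j+O(1)$. After shifting all indices of $C$ by $O(1)$, this index equals $i+j$ for $K$-good triangles that form a fraction $\Omega(1)$ of all triangles. Let $G$ be the set of pairs $(i,j)$ that arise from them.

Let $f,g,h$ be the distributions of the indices in $A,B,C$. By Observation~\ref{obs:extremal}, the pairs with $f(i)g(j)h(i+j)<R^{-10}$ account for a fraction $o(1)$ of the triangles. Since $R^\eta\to1$, the same observation gives
\begin{equation}\label{eq:young}
\sum_{(i,j)\in G}\big(f(i)g(j)h(i+j)\big)^{2/3}=\Omega(1).
\end{equation}

\emph{Step 1. Uniform weights.}
Let $X_a=\{i:2^{-a-1}<f(i)\le2^{-a}\}$ and $x_a=f(X_a)$, so that $|X_a|\le2^{a+1}x_a$. Define $Y_b,y_b$ from $g$ and $Z_c,z_c$ from $h$ in the same way. The pairs with $(i,j,i+j)\in X_a\times Y_b\times Z_c$ contribute to~\eqref{eq:young} an amount
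\[
W_{abc}\le2^{-2(a+b+c)/3}\min\big(|X_a||Y_b|,\,|Y_b||Z_c|,\,|Z_c||X_a|\big).
\]
With $d=\max(a,b,c)-\min(a,b,c)$, this is at most $4\cdot2^{-d/3}(x_a+y_b+z_c)$. So for a large constant $d_0$, the triples with $d\le d_0$ still contribute $\Omega(1)$. For these triples,
\[\sqrt{W_{abc}}=O\big((x_ay_bz_c)^{1/3}\big)=O(x_a+y_b+z_c),\]
and hence $\sum\sqrt{W_{abc}}=O(1)$. It follows that one of them has $W_{abc}=\Omega(1)$.

Put $M=2^a$ and restrict $G$ to the $\Omega(M^2)$ pairs of this triple. Deleting at most half of the pairs, we may assume that each $i$ that occurs is in $\Omega(M)$ pairs. Let $X,Y,Z$ be the sets of values of $i$, $j$ and $i+j$. They have size $\Theta(M)$, and $f,g,h$ are $\Theta(1/M)$ on them. In particular $M=O(R)$, so each index in $X$ or $Y$ belongs to $n^{1-o(1)}$ lines. It remains to prove that $M\ge R/D^{O(1)}$.

\emph{Step 2. A set with few differences.}
By the Cauchy--Schwarz inequality, $i+j=i'+j'$ has $\Omega(M^3)$ solutions with $i,i'\in X$ and $j,j'\in Y$. A second application shows that $x_1-x_2=x_3-x_4$ has $\Omega(M^3)$ solutions in $X$. So there is an $X'\subset X$ of size $\Omega(M)$ with
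\begin{equation}\label{eq:growth}
|kX'-kX'|\le k^{O(1)}M\qquad(k\ge2).
\end{equation}

There are $\Omega(M)$ values $j$ that are paired in $G$ with $\Omega(M)$ elements of $X'$. For each of them, $j+X'$ contains $\Omega(M)$ elements of $Z$. A maximal disjoint family of these translates therefore has $O(1)$ members, and so these values $j$ are covered by $O(1)$ translates of $X'-X'$. We obtain a set $G'\subset G$ of $\Omega(M^2)$ pairs with $i\in X'$ and with $j$ in a single translate of $X'-X'$. Let $X^*,Y^*,Z^*$ be the sets of values of $i$, $j$ and $i+j$ on $G'$. All differences within each of these three sets belong to $Q=3X'-3X'$.

\emph{Step 3. Differences occur at every scale.}
We claim that for a large constant $k_0$,
\begin{equation}\label{eq:scales}
Q\cap(s,D^{k_0}s]\ne\emptyset\qquad\text{whenever }D\le s\le R/D^{k_0+1}.
\end{equation}
Suppose that this fails for some $s$. Then each of $X^*,Y^*,Z^*$ splits into clusters of diameter at most $s$ whose $(D^{k_0}s/2)$-neighborhoods are disjoint. Consider the clusters of $X^*$ whose $f$-mass is less than $1/C_0$ of the $f$-mass of their neighborhood. They have total mass at most $1/C_0$, so they contain $O(M/C_0)$ indices and occur in $O(M^2/C_0)$ pairs. The same holds for $Y^*$ and $Z^*$. For a large constant $C_0$, independent of $k_0$, some pair of $G'$ thus avoids all such clusters.

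Let $v$ be the position of a $K$-good triangle that gives this pair. The lines with indices in its three clusters pass within $2s\delta$ of $v$. The lines that pass within $2D^{k_0-1}s\delta$ of $v$ have indices in the three neighborhoods. Hence
\[\pi(v,2D^{k_0-1}s\delta)\le C_0^3\,\pi(v,2s\delta).\]
By~\eqref{eq:good}, $(1+1/K)^{k_0-1}\le C_0^3$. This is false for large $k_0$, which proves~\eqref{eq:scales}.

Finally, take any integer $N\in[0,R/D]$. While $N\ge D^{k_0+1}$, subtract from $N$ an element of $Q\cap(N/D^{k_0},N]$, which exists by~\eqref{eq:scales}. This ends after at most $D^{k_0}\ln R+1\le D^{k_0+1}$ steps. So for $k=3\lceil D^{k_0+1}\rceil$, every such $N$ is within $D^{k_0+1}$ of an element of $kX'-kX'$. Thus $|kX'-kX'|\ge R/D^{O(1)}$, and~\eqref{eq:growth} gives $M\ge R/D^{O(1)}$.
\end{proof}

It remains to return to the primal plane.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
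Suppose that the theorem fails for infinitely many $n$. After a rotation, the counterexamples are low-degree sets, so Lemma~\ref{lem:freiman} applies to them.

In the normalized dual coordinates, write~\eqref{eq:dual} as $aU+bV=c$, where $a$ and $b$ are the two coefficients displayed there and $c$ is an affine function of $(x,y)$. Let $\Omega_0$ be the smallest horizontal strip containing $A$ and $B$. The affine function $a+b$ of $y$ is positive on $A$ and on $B$, and hence on $\Omega_0$. So the projective map
\[(x,y)\mapsto\Big(\frac c{a+b},\frac b{a+b}\Big)\]
takes $S\cap\Omega_0$ to a low-degree set. A point of $A$ whose dual line has intercept $\iota=O(1)$ is mapped to $(\iota,0)+O(R^{-2})$, and such a point of $B$ is mapped to $(\iota,1)+O(R^{-2})$.

A constant fraction of $X$ lies among $R$ consecutive integers, and the same holds for $Y$. A translation and a horizontal shear move both ranges into $\{0,\dots,R\}$. The resulting low-degree set has dense rows with exponent $O(1)$, which contradicts Lemma~\ref{lem:rows}.
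\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:space}]
Let $d\ge3$, and let $F$ be a face of the convex hull with $d-2$ vertices. The quotient of $\R^d$ by the affine hull of $F$ is three-dimensional, and the other $n-d+2$ points are mapped into an open half-space bounded by a plane through the origin. Central projection takes them to a planar set in general position. Every empty triangle of this set corresponds to three points that form an empty simplex with $F$. Apply Theorem~\ref{thm:main} with an exponent between $\gamma$ and $1/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS}
A.~Balog and E.~Szemer\'edi.
\newblock A statistical theorem of set addition.
\newblock {\em Combinatorica}, 14(3):263--268, 1994.

\bibitem{BK}
I.~B\'ar\'any and G.~K\'arolyi.
\newblock Problems and results around the Erd\H{o}s--Szekeres convex polygon theorem.
\newblock In {\em Discrete and Computational Geometry (Tokyo, 2000)}, volume 2098 of {\em Lecture Notes in Computer Science}, pages 91--105. Springer, 2001.

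\bibitem{BMR}
I.~B\'ar\'any, J.-F. Marckert, and M.~Reitzner.
\newblock Many empty triangles have a common edge.
\newblock {\em Discrete and Computational Geometry}, 50(1):244--252, 2013.

\bibitem{BV}
I.~B\'ar\'any and P.~Valtr.
\newblock Planar point sets with a small number of empty convex polygons.
\newblock {\em Studia Scientiarum Mathematicarum Hungarica}, 41(2):243--266, 2004.

\bibitem{BMP}
P.~Brass, W.~Moser, and J.~Pach.
\newblock {\em Research Problems in Discrete Geometry}.
\newblock Springer, 2005.

\bibitem{CC}
M.~Charalambides and M.~Christ.
\newblock Near-extremizers of Young's inequality for discrete groups.
\newblock arXiv:1112.3716, 2011.

\bibitem{Christ}
M.~Christ.
\newblock A sharpened Hausdorff--Young inequality.
\newblock arXiv:1406.1210, 2014.

\bibitem{Erdos}
P.~Erd\H{o}s.
\newblock On some unsolved problems in elementary geometry.
\newblock {\em Matematikai Lapok. New Series}, 2(2):1--10, 1992.

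\bibitem{FHPV}
R.~Fabila-Monroy, C.~Hidalgo-Toscano, D.~Perz, and B.~Vogtenhuber.
\newblock No selection lemma for empty triangles.
\newblock arXiv:2210.00630, 2022.

\bibitem{Freiman}
G.~A. Freiman.
\newblock {\em Foundations of a Structural Theory of Set Addition}.
\newblock American Mathematical Society, 1973.

\bibitem{Gowers}
W.~T. Gowers.
\newblock A new proof of Szemer\'edi's theorem for arithmetic progressions of length four.
\newblock {\em Geometric and Functional Analysis}, 8(3):529--551, 1998.

\bibitem{KM}
M.~Katchalski and A.~Meir.
\newblock On empty triangles determined by points in the plane.
\newblock {\em Acta Mathematica Hungarica}, 51(3--4):323--328, 1988.

\bibitem{Lions}
P.-L. Lions.
\newblock The concentration-compactness principle in the calculus of variations. The locally compact case, part 1.
\newblock {\em Annales de l'Institut Henri Poincar\'e, Analyse Non Lin\'eaire}, 1(2):109--145, 1984.

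\bibitem{Mattila}
P.~Mattila.
\newblock {\em Geometry of Sets and Measures in Euclidean Spaces}.
\newblock Cambridge University Press, 1995.

\bibitem{RT}
M.~Reitzner and D.~Temesvari.
\newblock Stars of empty simplices.
\newblock arXiv:1808.08734, 2018.

\bibitem{TV}
T.~Tao and V.~Vu.
\newblock {\em Additive Combinatorics}.
\newblock Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
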